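\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{question}{Question}
\newtheorem*{conjecture}{Conjecture}
\numberwithin{equation}{section}

\newcommand{\h}{\hbar}
\newcommand{\om}{\omega}
\newcommand{\BP}{\mathbb P}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\Li}{\operatorname{Li}}
\newcommand{\Res}{\operatorname*{Res}}

\title{The topological recursion of a twist knot}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Each non-abelian branch of the $A$--polynomial of a twist knot carries a formal solution of the $q$--difference equation of its colored Jones function. Dijkgraaf, Fuji and Manabe proposed that series of this kind are produced by the topological recursion. Borot and Eynard turned the proposal into a conjecture for hyperbolic knots, which involves a theta characteristic and a base point.

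We show that the conjecture is false for every hyperbolic twist knot other than the figure-eight knot, for every choice of characteristic and base point. We also prove a corrected statement, to all orders and for all hyperbolic twist knots. The recursion is run on the rational curve defined by the $C$--polynomial of Garoufalidis and Sun, no theta functions appear, and the base point is replaced by an explicit divisor.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The perturbative series of a knot}\label{sub.pert}

Let $J_K(n)$ be the colored Jones polynomial of a knot $K$ in the $n$--dimensional representation, equal to $1$ for the unknot, and put
$$U_K(n)=(q^{n/2}-q^{-n/2})J_K(n).$$
Garoufalidis and L\^e \cite{GL} proved that this sequence satisfies a linear $q$--difference equation. We write $\hat A_K(L,M,q)$ for an equation of least order, where $L$ shifts $n$ by $1$ and $M=q^n$.

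Now put $q=e^\h$ and $M=e^u$, and let $L$ act by $u\mapsto u+\h$. A simple root $L(M)$ of $\hat A_K(L,M,1)$ determines a formal solution
\begin{equation}\label{eq.psi}
\psi=\exp\Big(\sum_{k\ge-1}\h^kS_k(u)\Big),\qquad \hat A_K\psi=0,\qquad e^{S_{-1}'}=L(M).
\end{equation}
For $k\geq0$ each $S_k$ is unique up to an additive constant. We call $\psi$ the \emph{perturbative series} of $K$ on the given branch. On the geometric branch it is the expected asymptotic expansion in the generalized volume conjecture; see Gukov \cite{Gu} and Dimofte--Gukov--Lenells--Zagier \cite{DGLZ}. Using $J_K$ in place of $U_K$ changes only $S_0$ and the constants.

\subsection{Does the $A$--polynomial compute the perturbative series?}

The term $S_{-1}=\int\log L\,d\log M$ depends only on a curve. Dijkgraaf, Fuji and Manabe \cite{DFM} proposed that the higher terms do too: they should come from the topological recursion of Eynard and Orantin \cite{EO}, applied to the curve of the $A$--polynomial. Their computations matched only after certain constants were adjusted by hand.

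Borot and Eynard \cite{BE} explained these constants by theta function corrections, and conjectured a formula for all the $S_k$ with $k\ge1$. They tested its first terms on the figure-eight knot and on one other punctured torus bundle. The figure-eight knot is also the subject of recent work of Hock and Shadrin \cite{HS}. We know of no all-order result for any other hyperbolic knot, and of no earlier counterexample. This leaves two questions.

\begin{question}\label{q.1}
Does the conjecture of Borot and Eynard hold beyond the figure-eight knot?
\end{question}

\begin{question}\label{q.2}
Is there an all-order formula, in terms of the topological recursion, for an infinite family of hyperbolic knots?
\end{question}

We answer the first question negatively and the second positively.

\subsection{The cyclotomic function and the $C$--curve}\label{sub.C}

Our starting point is an idea of Garoufalidis and Sun \cite{GS}. They replace $J_K$ by its coefficients $\hat J_K$ in Habiro's expansion \cite{H}
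\begin{equation}\label{eq.habiro}
J_K(n)=\sum_{k\ge0}C(n,k)\hat J_K(k),\qquad C(n,k)=\prod_{i=1}^k(q^n+q^{-n}-q^i-q^{-i}).
\end{equation}
Let $K_p$ be the twist knot with $p$ full twists, so that $K_1=3_1$, $K_{-1}=4_1$, $K_2=5_2$ and $K_{-2}=6_1$. It is hyperbolic for $p\ne0,1$, which we assume from now on. Masbaum's formula \cite{Ma}, in the form used in \cite{GS}, is the single sum
\begin{equation}\label{eq.masbaum}
\hat J_{K_p}(k)=\sum_{j=0}^k(-1)^{k+j}q^{k(k+3)/2+pj(j+1)+j(j-1)/2}\frac{(1-q^{2j+1})(q)_k}{(q)_{k+j+1}(q)_{k-j}},
\end{equation}
where $(q)_k=(1-q)\cdots(1-q^k)$. The recursion of \eqref{eq.masbaum} specializes at $q=1$ to the $C$--polynomial $C_p(E,Q)$. Garoufalidis and Sun show that the $A$--curve maps with degree two onto the $C$--curve, and they state that the latter has genus zero.

We shall use the following parametrization. Put $w=Y+Y^{-1}$ and define polynomials in $w$ by
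$$[m]=\frac{Y^m-Y^{-m}}{Y-Y^{-1}},\qquad V_m=[m+1]-[m],\qquad R=[p]\,V_{p-1}.$$
Let $d=\deg R+1$. Thus $d=2p-1$ for $p>0$ and $d=2|p|$ for $p<0$. Put
\begin{equation}\label{eq.param}
Q=\frac{V_p}{V_{p-1}},\qquad t=w-\frac1R .
\end{equation}
The identities $V_p-V_{p-1}=(w-2)[p]$ and $V_p^2-wV_pV_{p-1}+V_{p-1}^2=2-w$ give
\begin{equation}\label{eq.key}
1-tQ+Q^2=\frac1R,\qquad 1-wQ+Q^2=\frac{1-Q}{R}.
\end{equation}
The map $w\mapsto(E,Q)=(-QR,Q)$ parametrizes the $C$--curve (see Section~\ref{sub.alex}), so we refer to the $w$--line $\BP^1$ by that name. Let $\pi\colon\Sigma\to\BP^1$ be the double cover on which
\begin{equation}\label{eq.LM}
M+M^{-1}=t,\qquad L=\frac{1-QM}{Q-M}.
\end{equation}
Its covering involution $\iota$ sends $(L,M)$ to $(L^{-1},M^{-1})$. The second equation says that $Q=(1+LM)/(L+M)$, as in the map $\phi$ of \cite{GS}. We call the zeros of $dt$ \emph{turning points}. They are the roots of $R^2+R'$.

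\begin{proposition}\label{prop.curve}
{\rm(a)} There are $2d-2$ turning points. They are simple, and $t\ne\pm2$ at each of them.

{\rm(b)} The map $(L,M)$ is birational from $\Sigma$ to the non-abelian component of the $A$--polynomial curve of $K_p$, and $dL\neq0$ above each turning point.
\end{proposition}

\subsection{What is the topological recursion?}\label{sub.TR}

Near a turning point $a$, let $\xi\mapsto\bar\xi$ be the nontrivial involution that preserves $t$. Put
$$\om_{0,1}=\log L\,d\log M=\eta\,dt,\qquad \om_{0,2}=B=\frac{dw_1\,dw_2}{(w_1-w_2)^2}.$$
For $2g-2+(n+1)>0$ and $I=(w_1,\dots,w_n)$ define
$$\om_{g,n+1}(w_0,I)=\sum_a\Res_{\xi=a}\frac{\frac12\int_{\bar\xi}^{\xi}B(w_0,\cdot)}{\om_{0,1}(\xi)-\om_{0,1}(\bar\xi)}\Big(\om_{g-1,n+2}(\xi,\bar\xi,I)+{\sum}'\om_{g_1,1+|I_1|}(\xi,I_1)\,\om_{g_2,1+|I_2|}(\bar\xi,I_2)\Big).$$
The inner sum is over $g_1+g_2=g$ and $I_1\sqcup I_2=I$, and the prime excludes the terms that contain $\om_{0,1}$. The choice of branches of $M$ and $\log L$ has no effect on the result.

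We use the following standard facts \cite{EO,BEO}. For $2g-2+n>0$ the form $\om_{g,n}$ is symmetric and rational, with poles only at turning points and with no residues. We have
\begin{equation}\label{eq.03}
\om_{0,3}=\sum_ac_a\prod_{i=1}^3\frac{dw_i}{(w_i-a)^2},\qquad c_a=-\frac1{t''(a)\eta'(a)}\ne0 .
\end{equation}
Finally, the \emph{loop equations} hold at each turning point $a$. The linear one says that $\om_{g,n+1}(\xi,I)+\om_{g,n+1}(\bar\xi,I)$ is holomorphic at $\xi=a$. The quadratic one says that the large bracket above, with the prime removed, has a double zero at $\xi=a$.

\subsection{The perturbative series of twist knots}

Define a divisor of degree one, supported at the poles of $t$, by
$$D=\frac12\sum_{R(r)=0}(r)+\frac{3-d}2\,(\infty).$$
If $\Omega$ is a primitive of a form $\om$, then $\int_D^w\om$ stands for $\Omega(w)-\frac12\sum_r\Omega(r)-\frac{3-d}2\Omega(\infty)$.

\begin{theorem}\label{thm.1}
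For every $p\ne0,1$, the perturbative series of $K_p$ on any non-abelian branch satisfies
$$e^{2S_0}=\frac{\mathrm{const}}{R}\,\frac{dw}{dt},\qquad
S_k=\sum_{\substack{2g-2+n=k\\ n\ge1}}\frac1{n!}\int_D^w\!\cdots\int_D^w\om_{g,n}+\mathrm{const}\quad(k\ge1).$$
\end{theorem}

This answers Question~\ref{q.2}.

\subsection{Relation with the conjecture of Borot and Eynard}

Borot and Eynard run the recursion on the $A$--curve $\Sigma$ itself, which has positive genus. They correct it by derivatives of a theta function, and form the resulting \emph{non-perturbative kernel} at the divisor $(P)+(\iota P)-(o)-(\iota o)$. Here $P\in\Sigma$ is the variable point and $o$ is a base point. Let $\jmath_k(P)$ be the coefficient of $\h^k$ in one half of the logarithm of this kernel. In our normalization, their prediction for a hyperbolic knot is as follows.

\begin{conjecture}[Borot--Eynard \cite{BE}]
There are a base point $o$ and a theta characteristic such that $S_k-\jmath_k$ is constant for every $k\ge1$.
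\end{conjecture}

We need only the term $\jmath_1$, which is written out in \eqref{eq.BE}. If $o$ is a zero of $dM$, some integrals from $o$ diverge, and we allow their divergent terms to be regularized in any way.

\begin{theorem}\label{thm.2}
If $p\notin\{-1,0,1\}$, then $S_1-\jmath_1$ is not constant for $K_p$, for any base point and any theta characteristic. Hence the conjecture is false for $5_2$, for $6_1$, and for every hyperbolic twist knot other than $4_1$.
\end{theorem}

This answers Question~\ref{q.1}.

\subsection{Plan of the proof}

In Section~\ref{sec.2} we prove Proposition~\ref{prop.curve}(a) and deduce Theorem~\ref{thm.2} from Theorem~\ref{thm.1}. Section~\ref{sec.3} reviews formal Gaussian integration, and introduces a regularity condition at a turning point.

Section~\ref{sec.4} proves Proposition~\ref{prop.curve}(b) and Theorem~\ref{thm.1}. The cyclotomic formula turns $\psi$ into a double Gaussian integral. From this integral we show that $\psi$ is regular at the turning points, and that the $S_k$ with $k\geq 1$ have no other poles. The series built from the topological recursion has the same two properties. On a rational curve they determine the series, because a holomorphic function on $\BP^1$ is constant. Section~\ref{sec.5} contains an example and some questions, and the Appendix lists the first few curves.

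\subsection{Attributions}

The passage to the cyclotomic function, the $C$--curve and the map $\phi$ come from \cite{GS}. The role of the involution $\iota$ was recognized in \cite{BE}. Formal Gaussian integrals of quantum dilogarithms are standard in this subject \cite{DGLZ,GSW}. Our regularity condition is a local form of the $x$--$y$ duality of Alexandrov, Bychkov, Dunin-Barkowski, Kazarian and Shadrin \cite{ABDKS}. We prove what we need of it directly, by deriving a second-order equation from the loop equations in the manner of Bouchard--Eynard \cite{BoE} and Eynard--Garcia-Failde \cite{EG}. Wave functions attached to divisors also appear in \cite{EG}.

\section{Proof of Proposition~\ref{prop.curve}(a) and Theorem~\ref{thm.2}}\label{sec.2}

\subsection{Proof of Proposition~\ref{prop.curve}(a)}

The polynomial $R$ has leading coefficient $\pm1$, and its roots are simple and lie in $(-2,2)$. Since $t'=(R^2+R')/R^2$, there are $2d-2$ turning points counted with multiplicity, and they are algebraic integers. With $Y=e^y$, put
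$$T=(w+2)R-1=\frac{\sinh((2p-\frac12)y)}{\sinh(y/2)},\qquad N=p(2p-1).$$
The roots of $T$ are the numbers $\zeta+\zeta^{-1}$ with $\zeta^{4p-1}=1\ne\zeta$. They remain distinct modulo every prime above $2$. Hence both $T$ and $(w-2)R-1\equiv T\pmod 2$ have simple roots. So $t+2$ and $t-2$ have simple zeros, and $t\neq\pm2$ at a turning point.

The closed form of $T$ gives
\begin{align}
(w^2-4)T''+2(w+1)T'&=2NT,\label{eq.ode1}\\
(w+2)\big(2(w-2)T'+T\big)^2&=(8N+1)\big((w-2)T^2+4\big).\label{eq.ode2}
\end{align}
At $w=-2$, equation \eqref{eq.ode1} and its derivative give $R=N$ and $R'=-N(N-1)/6$. So $-2$ is not a turning point.

Suppose that $w$ is a multiple root of $R^2+R'$. At $w$ we have $R\ne0$, $R'=-R^2$ and $R''=2R^3$. Hence $T'=-RT$ and $T''=2R^2T$, and $T\ne0$ because $T$ has simple roots. Equation \eqref{eq.ode1} becomes
\begin{equation}\label{eq.N}
N=(w^2-4)R^2-(w+1)R .
\end{equation}
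Substitute this value of $N$ in \eqref{eq.ode2} and divide by $4R(w+2)^2$. The result is
$$1+(7-3w)R+(w-2)(3w-4)R^2-(w+2)(w-2)^2R^3=0 .$$
Thus $R(w)$ is an algebraic unit. After replacing $w$ by a Galois conjugate, we may assume that $|R(w)|\le1$. Then $w$ is within distance $1$ of the interval $[-2,2]$. On that region $|w^2-4|\le5$ and $|w+1|\le4$, so \eqref{eq.N} gives $N\le9$.

This leaves $p=-1$ and $p=2$. For $p=-1$ we have $R^2+R'=w(w-2)$. For $p=2$ we have $R''=2$ and $R'^2=4R+1$. A multiple root would then satisfy $R^3=1$ and $R^4=4R+1$, which is impossible. \qed

\subsection{Proof of Theorem~\ref{thm.2}}

We assume Theorem~\ref{thm.1} and Proposition~\ref{prop.curve}. Let $\om^\Sigma_{g,n}$ be the forms that the recursion produces on $\Sigma$ from a normalized bidifferential $B^\Sigma$. Let $\mathcal B_i$ be the $B$--cycles of $\Sigma$. Write $\int_\bullet=\int_o^P+\int_{\iota o}^{\iota P}$, along a path and its image under $\iota$. The definition in \cite{BE} reads
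\begin{equation}\label{eq.BE}
2\jmath_1=\int_\bullet\om^\Sigma_{1,1}+\frac16\int_\bullet\!\int_\bullet\!\int_\bullet\om^\Sigma_{0,3}
+\sum_i\theta_i\int_\bullet\!\int_\bullet\!\oint_{\mathcal B_i}\om^\Sigma_{0,3}
+\sum_{i,j}\theta_{ij}\int_\bullet\!\oint_{\mathcal B_i}\!\oint_{\mathcal B_j}\om^\Sigma_{0,3}+\mathrm{const}.
\end{equation}
Here $\theta_i$ and $\theta_{ij}$ are normalized derivatives of the theta function. Its argument depends on $P$ only through the integrals $\int_\bullet$ of holomorphic forms. These vanish, because $\Sigma/\iota$ is rational and so every holomorphic form is odd under $\iota$. Therefore the $\theta_i$ and $\theta_{ij}$ are constants. We let them be arbitrary.

Put $w=\pi(P)$, and write $o$ also for $\pi(o)$. We compute $\jmath_1$ modulo functions with at most simple poles at the turning points. By Proposition~\ref{prop.curve}(a), the recursion on $\Sigma$ takes residues at two points $b,\iota b$ above each turning point $a$. The analogue of \eqref{eq.03} is
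$$\om_{0,3}^\Sigma=\sum_bc_{\pi(b)}\prod_{i=1}^3\frac{B^\Sigma(P_i,b)}{dw(b)}.$$
The form $B^\Sigma(P,P')+B^\Sigma(\iota P,P')-\pi^*B$ is holomorphic and even in $P$, so it is zero. Hence
$$\int_\bullet\frac{B^\Sigma(\cdot,b)}{dw(b)}=\frac1{o-a}-\frac1{w-a},$$
and this is the same for $b$ and for $\iota b$. On the other hand, $\oint_{\mathcal B_i}B^\Sigma(\cdot,b)$ is the value at $b$ of a holomorphic form, so it changes sign when $b$ is replaced by $\iota b$. The terms with $\theta_i$ therefore cancel. The terms with $\theta_{ij}$ have only simple poles.

The polar terms of $\om_{1,1}$ of orders four and three depend only on $\om_{0,1}$. So $\om^\Sigma_{1,1}-\pi^*\om_{1,1}$ has at most double poles. Altogether, modulo simple poles,
$$\jmath_1\equiv\int^w\om_{1,1}+\frac16\sum_ac_a\Big(\frac1{o-a}-\frac1{w-a}\Big)^3 .$$
If $o$ is itself a turning point, this holds at every turning point $a\ne o$.

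At a turning point $R'(a)=-R(a)^2$, so
$$\int_D^w\frac{d\xi}{(\xi-a)^2}=-\frac1{w-a}-\frac{R'(a)}{2R(a)}=\frac{R(a)}2-\frac1{w-a}.$$
Theorem~\ref{thm.1} now gives
$$S_1=\int^w\om_{1,1}+\frac16\sum_ac_a\Big(\frac{R(a)}2-\frac1{w-a}\Big)^3+\mathrm{const}.$$
Suppose that $S_1-\jmath_1$ is constant. Comparing double poles, we get
\begin{equation}\label{eq.obstruction}
\frac{R(a)}2=\frac1{o-a}\qquad\text{for every turning point }a\ne o .
\end{equation}
Since $R(a)\neq0$, we have $o\ne\infty$. So the polynomial $(w-o)R+2$, of degree $d$, vanishes at $2d-3$ or more points. This is impossible for $d\ge4$.

If $d=3$, then $o$ must be the fourth turning point, and $R^2+R'=(w-o)^2R+2(w-o)$. Here $R=w^2-w$, so this says that $R\cdot((w-o)^2-R)=2o-1$. It follows that $R=(w-o)^2$, which is false. Finally, $d\ge3$ whenever $p\notin\{-1,0,1\}$. \qed

\section{A crash course on formal Gaussian integration}\label{sec.3}

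A \emph{WKB series} is an expression $F=e^{S/\h}\sum_{k\ge0}\h^kA_k$ in which the \emph{phase} $S$ and the \emph{amplitudes} $A_k$ are holomorphic. We write $F\doteq G$ when $F/G$ depends on $\h$ only.

Suppose that $S(v,x)$ has a nondegenerate critical point in the variables $v$. Then $\int F\,dv$ denotes the stationary phase expansion at that point, without the power of $2\pi\h$. It is a WKB series in the parameters $x$. Its phase is the critical value, and its leading amplitude is $A_0/\sqrt{\det S_{vv}}$ up to a constant. The higher amplitudes are universal polynomials in $S_{vv}^{-1}$ and in the derivatives of the $A_k$ and of $S_{vv}$, divided by the same square root.

These integrals are invariant under holomorphic changes of variables and under shifts $v\mapsto v+\h$. They satisfy Fubini's theorem, and total derivatives integrate to zero; see \cite{BGRT,GSW}.

We also use the following elementary fact. Suppose that $\sum_ic_i(v,\h)F(v+i\h)=0$ with holomorphic $c_i$, and that $e^{S'}$ is a simple root of $\sum_ic_i(v,0)Z^i$. Then each $A_k$ satisfies a linear differential equation of first order with nonvanishing leading coefficient. So $S$ determines $F$ up to $\doteq$, and $F$ continues holomorphically to every point where the root stays simple and nonzero.

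The basic example is the expansion of $(X;q)_\infty$,
$$f(X)=\exp\Big(\sum_{k\ge0}\frac{B_k}{k!}\,\h^{k-1}\Li_{2-k}(X)\Big),\qquad f(X)=(1-X)f(qX),$$
where the $B_k$ are the Bernoulli numbers. It is a WKB series away from $X=1$. For matching branches we have
\begin{gather}
f(X)f(q/X)\doteq\exp\Big(-\frac{(\log(-X)-\h/2)^2}{2\h}\Big),\label{eq.inv}\\
\frac1{f(e^v)}\doteq\int e^{v\lambda/\h}f(qe^\lambda)\,d\lambda,\qquad f(qe^v)\doteq\int\frac{e^{-v\lambda/\h}}{f(e^\lambda)}\,d\lambda .\label{eq.four}
\end{gather}
The critical point in \eqref{eq.four} is $e^\lambda=1-e^v$. In each identity the two sides satisfy the same difference equation of first order, and this proves it.

Now let $a$ be a zero of $dt$, and let $\eta$ be holomorphic at $a$ with $d\eta(a)\ne0$. Consider a series
$$F=e^{\int\eta\,dt/\h}\Big(\frac{dw}{dt}\Big)^{1/2}\sum_k\h^kA_k(w),$$
with the $A_k$ meromorphic at $a$. In a punctured neighborhood of $a$ it has a Fourier transform
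$$\int e^{-t\eta/\h}F\,dt\doteq e^{-\int t\,d\eta/\h}\Big(\frac{dw}{d\eta}\Big)^{1/2}\sum_k\h^kA_k^\vee(w).$$
We normalize it so that
\begin{equation}\label{eq.tri}
A_k^\vee=A_k+\sum_{j<k}\mathcal D_{k-j}A_j ,
\end{equation}
where the $\mathcal D_i$ are differential operators with meromorphic coefficients that depend only on $t$ and $\eta$. The transform turns $\h\partial_t$ into multiplication by $\eta$. It turns multiplication by $t$ into the operator $t(\eta)-\h\partial_\eta$ on $(dw/d\eta)^{1/2}\sum_k\h^kA_k^\vee$.

\begin{definition}
The series $F$ is \emph{regular at $a$} if all the $A_k^\vee$ are holomorphic at $a$.
\end{definition}

\begin{lemma}\label{lem.morse}
Let $G(v,t)$ be a WKB series with phase $S$ and nonvanishing leading amplitude. Suppose that the functions $\partial S/\partial v_i$ have independent differentials, and that they cut out a curve with local coordinate $w$ near a point $w_0$. Suppose that $t$ is not constant on this curve, and put $F=\int G\,dv$ and $\eta=\partial S/\partial t$.

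{\rm(a)} If $dt(w_0)\ne0$, then all the coefficients of $\log F$ are holomorphic at $w_0$.

{\rm(b)} If $dt(w_0)=0$, then $d\eta(w_0)\ne0$ and $F$ is regular at $w_0$.
\end{lemma}

\begin{proof}
The kernel of $S_{vv}$ consists of the tangent vectors to the curve that are killed by $dt$. This gives (a).

The kernel of the Hessian of $S-t\eta$ in the variables $(v,t)$, with $\eta$ as a parameter, consists of the tangent vectors that are killed by $d\eta$. A nonzero tangent vector killed by both $dt$ and $d\eta$ would give a linear relation among the differentials of the $\partial S/\partial v_i$. So in case (b) we have $d\eta\neq0$, and this Hessian is nondegenerate. By Fubini's theorem the Fourier transform of $F$ equals $\iint e^{-t\eta/\h}G\,dv\,dt$, which is holomorphic at $w_0$.
\end{proof}

\section{The perturbative series of twist knots}\label{sec.4}

\subsection{From the cyclotomic sum to an integral}

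In this section $Q=e^\kappa$, $Y=e^y$ and $M=e^u$ are independent variables, until we restrict them to a critical point. We keep the notation $w=Y+Y^{-1}$ and $t=M+M^{-1}$. For $n\ge1$, $k\geq0$ and $j\in\BZ$ put
$$F(n,k,j)=(q^{n/2}-q^{-n/2})\,C(n,k)\,\frac{(-1)^{k+j}q^{k(k+3)/2+(p+\frac12)j(j+1)}(q)_k}{(q)_{k+j+1}(q)_{k-j}},$$
with $1/(q)_m=0$ for $m<0$. On such terms we set $M=q^n$, $Q=q^{k+1}$ and $Y=q^{j+1/2}$. By \eqref{eq.habiro} and \eqref{eq.masbaum}, $U_{K_p}(n)$ is a constant multiple of the finite sum $\sum_{k,j}(Y-Y^{-1})F$. The summand satisfies
\begin{equation}\label{eq.shifts}
\begin{aligned}
(Q-qM)\,F(n+1,k,j)&=q^{1/2}(1-QM)\,F,\\
(1-q^{1/2}Qw+qQ^2)\,F(n,k+1,j)&=q(1-Q)(1-tQ+Q^2)\,F,\\
(1-q^{1/2}QY)\,F(n,k,j+1)&=-(q^{1/2}Y)^{2p+1}(1-q^{-1/2}Q/Y)\,F.
\end{aligned}
\end{equation}
The same three equations, with shifts of $u,\kappa,y$ by $\h$, hold for the WKB series
$$\Phi=\exp\Big(\frac{-\frac12u^2+(p+\frac12)y^2+\pi i(m_1u+m_2y+2m_3\kappa)}\h\Big)\,\frac{Q\,f(q^{1/2}QY)\,f(q^{1/2}Q/Y)}{f(QM)\,f(Q/M)\,f(Q)}.$$
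Here $m_1,m_2$ are odd integers and $m_3$ is an integer. The phase $S$ of $\Phi$ satisfies
$$e^{S_u}=\frac{1-QM}{Q-M},\qquad e^{S_\kappa}=\frac{(1-Q)(1-tQ+Q^2)}{1-wQ+Q^2},\qquad e^{S_y}=\frac{Y^{2p}(Q-Y)}{1-QY}.$$
By \eqref{eq.key}, the last two expressions equal $1$ on the curve \eqref{eq.param}. The first is the function $L$ of \eqref{eq.LM}. Near a generic point of the curve we choose $m_2,m_3$ so that $S_\kappa=S_y=0$ along it, and we put
\begin{equation}\label{eq.int}
\psi=\iint(Y-Y^{-1})\,\Phi\,d\kappa\,dy=\iint Q^{-1}\Phi\,dQ\,dw .
\end{equation}
In the variables $(Q,w,t)$ we have
\begin{equation}\label{eq.mixed}
S_{Qt}=-\frac1{1-tQ+Q^2},\qquad S_{Qw}=\frac1{1-wQ+Q^2},\qquad S_{wt}=0 .
\end{equation}
Let $H$ be the Hessian of $S$ in $(Q,w)$. Differentiating $S_Q=S_w=0$ along the curve gives $\det H\cdot dw=S_{Qw}S_{Qt}\,dt$. So the critical point is nondegenerate at a generic point of the curve.

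We use the following case of the AJ conjecture, proved by L\^e \cite{Le}. The operator $\hat A_{K_p}$ has order $d+1$. At $q=1$ it equals $(L-1)A_p(L,M)$ up to a function of $M$. Here $A_p$ is the non-abelian factor of the $A$--polynomial, written in the square $M$ of the meridian eigenvalue, and it is irreducible of degree $d$ in $L$.

\begin{lemma}\label{lem.rec}
The series \eqref{eq.int} is annihilated by $\hat A_{K_p}$.
\end{lemma}

\begin{proof}
For a polynomial $g(Q,w)$, let $\mu_M(g)$ denote either $\sum_{k,j}(Y-Y^{-1})Fg$ or $\iint(Y-Y^{-1})\Phi g\,d\kappa\,dy$. We derive relations that hold in both cases.

First telescope in $k$ against $Q^{i-1}w^m(1-q^{-1/2}Qw+q^{-1}Q^2)$. The sum has no boundary term at $k=0$, since the last factor vanishes there for $j=0,-1$. For $i,m\ge0$ we get
\begin{equation}\label{eq.I}
\mu_M\Big(Q^{i-1}w^m\big(q^i(1-Q)(1-tQ+Q^2)-1+q^{-1/2}Qw-q^{-1}Q^2\big)\Big)=0 .
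\end{equation}
The argument of $\mu_M$ is a polynomial, even when $i=0$.

Next telescope in $j$ against $Q^i(1-q^{-1/2}QY)(q^{-1/2}Y)^m$, for $m=-p$ and for $m=-p-1$, and subtract. For $i\ge0$ we get
\begin{equation}\label{eq.II}
\mu_M(Q^i\mathcal P)=0,\qquad\mathcal P=q^{1/2}[p+1]-[p]-Q\big([p]-q^{-1/2}[p-1]\big).
\end{equation}

Give $Q$ weight $1$ and $w$ weight $2$. Relation \eqref{eq.I} eliminates $w$ without raising the weight, and its two terms of top weight have unit coefficients. The polynomial $\mathcal P$ has a single term of top weight $d+1$, again with a unit coefficient. So every $\mu_M(g)$ is a combination of $\mu_M(1),\dots,\mu_M(Q^d)$, with coefficients in $\BZ[q^{\pm1/2},t]$ that are the same in both cases. At $q=1$ this is reduction modulo the ideal
$$\mathcal I=\big(w-t-(1-tQ+Q^2),\ V_p-QV_{p-1}\big).$$

The first line of \eqref{eq.shifts} gives
$$\mu_{qM}\big((Q-qM)Q^i\big)=q^{1/2}\mu_M\big((1-QM)Q^i\big),\qquad0\le i\le d .$$
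For generic $M$ the element $Q-M$ is invertible modulo $\mathcal I$. Indeed, $Q=M$ forces $w=t$, and $V_p(t)\neq MV_{p-1}(t)$. So we can solve for the $\mu_{qM}(Q^i)$, and we obtain a first-order system of size $d+1$ over $\mathbb Q(q^{1/2},M)$.

Consequently one nonzero operator of order at most $d+1$ annihilates both $U_{K_p}$ and $\psi$. By L\^e's theorem it is $\hat A_{K_p}$ times a rational function.
\end{proof}

It follows that $(L,M)$ maps $\Sigma$ onto the curve $A_p=0$. This map is birational, since $Q=(1+LM)/(L+M)$ and $w=t+1-tQ+Q^2$. It also follows that \eqref{eq.int} is the perturbative series \eqref{eq.psi} of $K_p$.

The leading amplitude of $Q^{-1}\Phi$ is $((1-Q)(1-tQ+Q^2))^{-1/2}$, which equals $(1-wQ+Q^2)^{-1/2}$ on the curve. Using \eqref{eq.mixed} and \eqref{eq.key}, we find up to a constant that
\begin{equation}\label{eq.S0}
e^{2S_0}=\frac1{(1-wQ+Q^2)\det H}=-(1-tQ+Q^2)\frac{dw}{dt}=-\frac1R\frac{dw}{dt}.
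\end{equation}

For $k\ge1$, the expansion of \eqref{eq.int} in $(\kappa,y)$ expresses $S_k$ as a rational function of $M,Q,Y$. This function does not depend on the $m_i$ or on the branches of $f$. It is invariant under $M\mapsto M^{-1}$ and under $Y\mapsto Y^{-1}$. Hence $S_k$ is a rational function of $w$, and we now locate its poles.

\subsection{The points where $t$ is finite}\label{sub.alex}

\begin{lemma}\label{lem.finite}
Suppose that $t(w_0)\neq\infty$. If $w_0$ is not a turning point, then $S_k$ is holomorphic at $w_0$ for all $k\ge1$. If $w_0$ is a turning point, then $d\eta(w_0)\ne0$ and $\psi$ is regular at $w_0$.
\end{lemma}

\begin{proof}
The factor $\exp((-\frac12u^2+\pi im_1u)/\h)$ of $\Phi$ does not affect the $S_k$ with $k\geq1$. At a turning point it is a WKB series in $t$, since $t\ne\pm2$ there. We keep it at turning points and discard it elsewhere. It then suffices to present $\psi$ as in Lemma~\ref{lem.morse}.

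\emph{Case 1: $w_0\ne2$.} Here $Q$ is finite and $Q\ne1$. By \eqref{eq.key}, none of $QM^{\pm1}$, $QY^{\pm1}$, $Q$ equals $1$. So $Q^{-1}\Phi$ is a WKB series in $(Q,w,t)$, provided that we choose branches as follows.
\begin{itemize}
\item If $Q=0$, take principal branches and $m_3=0$.
\item If $t=\pm2$, take the same branch for $f(QM)$ and $f(Q/M)$. Their product is then holomorphic in $t$.
\item If $w_0=-2$, take the same branch for the two factors that contain $Y$, and use $\exp((p+\frac12)(y-\pi i)^2/\h)$ as the Gaussian factor. The integrand is then even in $y-\pi i$, and so it is holomorphic in $w$.
\end{itemize}
These choices are compatible with $S_Q=S_w=0$ along the curve. By \eqref{eq.mixed}, the Jacobian of $(S_Q,S_w)$ with respect to $(Q,t)$ is $-S_{Qt}S_{Qw}\neq0$. So Lemma~\ref{lem.morse} applies.

\emph{Case 2: $w_0=2$.} Here $Q=Y=1$ and $t=2-1/p$, so $M$ is a root of the Alexander polynomial. Three factors of $\Phi$ are singular, and we control them by the recursion of the cyclotomic function. By Fubini's theorem, $\psi$ is the integral of $h(Q)/(f(QM)f(Q/M))$ against $dQ$, apart from the factor in $u$ above, where
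$$h(Q)=\int\Phi_0\,dw,\qquad\Phi_0=e^{((p+\frac12)y^2+\pi i(m_2y+2m_3\kappa))/\h}\,\frac{f(q^{1/2}QY)f(q^{1/2}Q/Y)}{f(Q)} .$$
Put $N_i=\prod_{l=1}^i(1-q^{1/2-l}Qw+q^{1-2l}Q^2)$. Then
$$\Phi_0(q^{-i}Q)\prod_{l=1}^i(1-q^{-l}Q)=N_i\,\Phi_0(Q).$$
Expand $\mathcal P=\sum_{i=0}^{|p|}c_iN_i$, where the $c_i$ are Laurent polynomials in $Q$ and $q^{1/2}$. The proof of \eqref{eq.II} shows that $\int\Phi_0\mathcal P\,dw=0$. Therefore
\begin{equation}\label{eq.Crec}
\sum_{i=0}^{|p|}c_i\prod_{l=1}^i(1-q^{-l}Q)\;h(q^{-i}Q)=0 .
\end{equation}
The coefficient $c_0$ is the value of $\mathcal P$ at $w=q^{1/2}Q^{-1}+q^{-1/2}Q$, and it vanishes at $Q=q$. So we may divide \eqref{eq.Crec} by $1-Q/q$.

After this division, set $q=Q=1$. The terms with $i\ge2$ vanish. At $q=1$ we have $\mathcal P=(1-Q)V_{p-1}+(w-2)[p]$, and it follows that the other two coefficients are $1$ and $-p$. The characteristic equation at $Q=1$ is thus $1-pZ^{-1}=0$.

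The phase of $h$ corresponds to the root $Z=(1-Q)/(1-wQ+Q^2)=R(w)$. This tends to the simple root $R(2)=p$. Hence $h$ continues to a WKB series at $Q=1$, with nonvanishing leading amplitude. Since $M\ne1$, the remaining factors are holomorphic there, and $S_{Qt}=-p\ne0$. So Lemma~\ref{lem.morse} applies to the integral over $Q$.
\end{proof}

This completes the proof of Proposition~\ref{prop.curve}(b). Up to a change of normalization, \eqref{eq.Crec} is also a recursion of order $|p|$ for the sum \eqref{eq.masbaum}. It is therefore the non-commutative $C$--polynomial of \cite[Theorem~1]{GS}. Restoring the normalization turns $Z=R$ into $E=-QR$, which is the parametrization given in Section~\ref{sub.C}.

\subsection{The poles of $t$}

\begin{lemma}\label{lem.poles}
For $k\ge1$, the function $S_k$ is holomorphic at every pole of $t$.
\end{lemma}

\begin{proof}
The poles of $t$ are simple. We take $M\to\infty$, so that $1/M$ is a local coordinate. At $w=\infty$ we also take $Y\to\infty$. At the other poles $Y$ tends to a root of unity different from $\pm1$.

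Some arguments of $f$ in $\Phi$ tend to $\infty$, and we invert them using \eqref{eq.inv}. One or two arguments tend to $1$, and we take their logarithms $v_i$ as integration variables. If there is only one, we keep $y$ as the second variable. We claim that the integrand then has the form
\begin{equation}\label{eq.form}
e^{(\alpha u^2+\beta u)/\h+\gamma u}\;G(v,y,1/M)\prod_i\Big(f(q^{\nu_i}e^{v_i})\,e^{-k_iuv_i/\h}\Big)^{\epsilon_i}.
\end{equation}
Here $\epsilon_i=\pm1$, the $k_i$ are positive integers, and $\alpha,\beta,\gamma,\nu_i$ are constants. The factor $G$ is a WKB series near the limit point, with nonvanishing leading amplitude. Let $S^G$ denote its phase.

The limits follow from \eqref{eq.param} and \eqref{eq.key}, and are recorded in the table below. To find the $k_i$, we expand the quadratic part of the phase. It consists of $-\frac12u^2+(p+\frac12)y^2$, together with $-\frac12(\log X)^2$ for each large argument $X$ in the numerator and $+\frac12(\log X)^2$ for each one in the denominator.
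$$\begin{array}{l|l|l|c}
\text{pole}&\text{large arguments}&(v_i;\ \epsilon_i,\ k_i)&S^G_{yy}\text{ at the limit}\\\hline
{[p]=0}&QM&(\kappa;\,-1,\,1)&2p\\
V_{p-1}=0&QY,\ Q/Y,\ QM,\ Q&(\kappa-u;\,-1,\,1)&2p-1\\
w=\infty,\ p>0&QY,\ QM,\ Q&(\kappa-u;\,-1,\,2p),\ \ (\kappa-y;\,1,\,2p-1)&\\
w=\infty,\ p<0&\text{none}&(\kappa+u;\,-1,\,2|p|-1),\ \ (\kappa+y;\,1,\,2|p|-1)&
\end{array}$$
In the first two rows no term $uy$ occurs. In the first row the two dilogarithms that contain $Y$ contribute $-1$ to $S^G_{yy}$. This proves the claim.

Now replace each $f(q^{\nu_i}e^{v_i})^{\epsilon_i}$ by its integral \eqref{eq.four}, and substitute $\lambda_i=\lambda_i'-k_iu$. Up to a power of $M$, the $i$th factor of \eqref{eq.form} becomes
$$\int e^{-\epsilon_iv_i\lambda'_i/\h}\,G_i\big(\lambda_i',1/M\big)\,d\lambda_i' .$$
Here $G_i$ is a WKB series near $1/M=0$, because $f$ is now evaluated at a multiple of $e^{\lambda_i'}M^{-k_i}$. The phase of $G_i$ vanishes at $1/M=0$.

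By Fubini's theorem, $\psi$ is an explicit exponential in $u$ times a Gaussian integral over $(v,\lambda',y)$. The integrand is holomorphic at $1/M=0$, where its phase is $S^G(v,y,0)-\sum_i\epsilon_iv_i\lambda_i'$. The critical point converges, since $\lambda_i'=\epsilon_i\,\partial S^G/\partial v_i$ there. The limiting Hessian has determinant $\pm S^G_{yy}$, or $\pm1$ if $y$ is absent, and so it is nondegenerate.

Hence the integral is a WKB series at $1/M=0$ with nonvanishing leading amplitude. The explicit exponential contributes only to $S_{-1}$ and $S_0$.
\end{proof}

\subsection{The series of the topological recursion}

Define
$$\Psi=e^{\int\eta\,dt/\h}\Big(\frac1R\frac{dw}{dt}\Big)^{1/2}\exp\Big(\sum_{\substack{2g-2+n>0\\n\geq1}}\frac{\h^{2g-2+n}}{n!}\int_D^w\!\cdots\int_D^w\om_{g,n}\Big).$$

\begin{lemma}\label{lem.TR}
The series $\Psi$ is regular at every turning point $a$.
\end{lemma}

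\begin{proof}
We prove the same statement for a larger family of series. Let $I$ be a finite set of points of $\BP^1$, none of them a turning point or a pole of $t$. For $I\ne\emptyset$ put
$$W(I)=\sum_{g,n}\frac{\h^{2g-2+|I|+n}}{n!}\int_D^w\!\cdots\int_D^w\frac{\om_{g,|I|+n}(I,\cdot,\dots,\cdot)}{\prod_{\xi\in I}dt(\xi)},$$
with the term $\om_{0,1}$ omitted. Then $W(I)$ contains no negative power of $\h$. Put
$$\Psi_I=\Psi\sum_{\text{partitions of }I}\ \prod_{\text{blocks }I'}W(I').$$
Thus $\Psi_\emptyset=\Psi$. The $k$th amplitude of $\Psi_I$ has a pole at $w=a$ whose order is bounded in terms of $k$ alone. Indeed, each of its terms involves at most $k$ forms with $2g-2+n>0$, and each of these has $2g-2+n\le k$.

\emph{Step 1: a second-order equation.} Fix a small disc about $a$ that is invariant under $\xi\mapsto\bar\xi$ and contains $w$. It should contain no point of $I$, no pole of $t$ and no other turning point. In this step a prime means $d/dt$. Write $x=t(\xi)$ and $J(\xi)=\eta(\xi)/\h+W(\xi)$. We use three properties.
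\begin{enumerate}
\item As $\xi\to w$ we have $J(\xi)=1/(x-t)+\Psi'/\Psi+O(x-t)$. The term of order $\h^0$ follows from $\int_D^wB(\xi,\cdot)=d\log\big((\xi-w)R(\xi)^{-1/2}\big)$, and the other terms are immediate.
\item For fixed $\xi$ we have $J(\xi)'=W(\xi,w)$.
\item The series $\ell=J(\xi)+J(\bar\xi)$ and $\tau=J(\xi)J(\bar\xi)+W(\xi,\bar\xi)$ are meromorphic functions of $x$ in the disc, and their only pole is at $x=t$. This is the content of the loop equations, integrated in their remaining variables.
\end{enumerate}
Let $\ell_0$ and $\tau_0$ be the constant terms of $\ell$ and $\tau$ at $x=t$, and put $\bar J=J(\bar w)$. By (1) and (2),
$$\ell_0=\Psi'/\Psi+\bar J,\qquad\tau_0=\bar J\,\Psi'/\Psi+\bar J'.$$
Eliminating $\bar J$ gives $\Psi''-(\ell_0\Psi)'+\tau_0\Psi=0$.

By (3), $\ell_0$ and $\tau_0$ are the Cauchy integrals of $\ell$ and $\tau$ over the boundary of the disc. Put $s(t)=\eta(w)+\eta(\bar w)$ and $r(t)=\eta(w)\eta(\bar w)$, which are holomorphic in $t$. Separating the terms that contain only $\eta$, we obtain the case $I=\emptyset$ of
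\begin{multline}\label{eq.bpz}
\h^2\Psi_I''-\h(s\Psi_I)'+r\Psi_I\\
=\h\oint\frac{dx}{2\pi i}\left[\h\Big(\frac{\Psi_{I\xi}+\Psi_{I\bar\xi}}{x-t}\Big)'-\frac{\eta(\xi)\Psi_{I\bar\xi}+\eta(\bar\xi)\Psi_{I\xi}+\h\Psi_{I\xi\bar\xi}}{x-t}\right].
\end{multline}
Here $I\xi$ means $I\cup\{\xi\}$.

For general $I$, introduce parameters $\varepsilon_\zeta$ for $\zeta\in I$, with $\varepsilon_\zeta^2=0$. Add to $\int_D^w$ the functional that sends a form $\om$ to $\sum_\zeta\varepsilon_\zeta(\om/dt)(\zeta)$, and replace $\Psi$ by $\sum_{I'\subset I}\Psi_{I'}\prod_{\zeta\in I'}\varepsilon_\zeta$. Properties (1)--(3) continue to hold. The coefficient of $\prod_{\zeta\in I}\varepsilon_\zeta$ in the resulting equation is \eqref{eq.bpz}.

\emph{Step 2: removing the poles.} Let $A^\vee_{k,I}$ be the amplitudes of the Fourier transform of $\Psi_I$. Assume that they are holomorphic at $a$ for all $I$ and all indices less than $k$. By \eqref{eq.tri}, the pole orders of the $A^\vee_{k,I}$ at $a$ have a finite maximum $m$ as $I$ varies.

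The symbol $\mathcal H(t,\eta)=\eta^2-s(t)\eta+r(t)$ vanishes on the curve. Also $\partial_t\mathcal H\ne0$ at $a$, because $a$ is a simple zero of $dt$ and $d\eta(a)\neq0$. Take the Fourier transform of \eqref{eq.bpz} and extract the coefficient of $\h^{k+1}$. The amplitude $A^\vee_{k+1,I}$ drops out. What remains expresses $\partial_t\mathcal H\cdot\partial_\eta A^\vee_{k,I}$ as a sum of three kinds of terms:
\begin{itemize}
\item a holomorphic multiple of $A^\vee_{k,I}$;
\item a contour integral of holomorphic multiples of $A^\vee_{k,I\xi}$ and $A^\vee_{k,I\bar\xi}$;
\item holomorphic differential operators applied to amplitudes of index less than $k$, and contour integrals of such terms.
\end{itemize}
So $\partial_\eta A^\vee_{k,I}$ has a pole of order at most $m$ for every $I$. If $m\ge1$, this fails for a set $I$ that attains the maximum. Hence $m=0$, and the lemma follows by induction on $k$.
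\end{proof}

\subsection{Proof of Theorem~\ref{thm.1}}

By \eqref{eq.S0}, we may normalize $\psi$ so that it has the same phase and the same leading amplitude as $\Psi$. This gives the formula for $S_0$.

Let $\tilde S_k$ be the coefficient of $\h^k$ in $\log\Psi$, and fix $k\ge1$. Suppose that $S_j-\tilde S_j$ is constant for $j<k$. After multiplying $\psi$ by a series in $\h$, we may assume that these constants are zero. The amplitudes of $\psi$ and $\Psi$ then agree up to order $k-1$. At order $k$ they differ by $R^{-1/2}(S_k-\tilde S_k)$.

By \eqref{eq.tri}, the amplitudes of order $k$ of the two Fourier transforms differ by the same quantity. Both series are regular at each turning point, by Lemmas~\ref{lem.finite} and~\ref{lem.TR}. So $S_k-\tilde S_k$ is holomorphic at the turning points.

At every other point of $\BP^1$, the function $S_k$ is holomorphic by Lemmas~\ref{lem.finite} and~\ref{lem.poles}, and $\tilde S_k$ is holomorphic by its definition. Therefore $S_k-\tilde S_k$ is constant. \qed

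\section{Odds and ends}\label{sec.5}

\subsection{Motivation for the divisor $D$}

The term $S_0$ defines the one-form $e^{2S_0}dt=dw/R$, and $D$ is $-\frac12$ times its divisor. A wave function with a single base point $o$ would give $dw/(w-o)^2$ instead. The term $S_0$ is left out of the conjecture, but \eqref{eq.obstruction} shows that $S_1$ remembers it: the two one-forms must have the same logarithmic derivative at every turning point other than $o$.

For the figure-eight knot $R=1-w$, and the turning points are $0$ and $2$. Condition \eqref{eq.obstruction} then holds when $o$ is either one of them. This is why that knot does not reveal the obstruction.

It also gives a check of Theorem~\ref{thm.1}. With $\rho=(w-2)/w$, one finds
$$\int_D^w\om_{1,1}=\frac{\rho^3-15\rho-\rho^{-1}-\rho^{-3}}{384},\qquad\frac16\int_D^w\!\int_D^w\!\int_D^w\om_{0,3}=\frac{\rho^3-\rho^{-3}}{96}.$$
The sum of these two terms is
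$$S_1=-\frac{t^3-t^2-5t+17}{24\,\big((t+1)(t-3)\big)^{3/2}},\qquad\text{where }\ \big((t+1)(t-3)\big)^{1/2}=\frac{w(w-2)}{w-1}.$$
This is the known two-loop term of $4_1$ \cite{DGLZ}, once the normalizations of $\h$ and of the square root are matched.

\subsection{Questions}

Theorem~\ref{thm.1} uses the ordinary recursion on the quotient $\Sigma/\iota$. We have not proved the corresponding statement with theta functions on $\Sigma$.

\begin{question}
Does the formula of Borot and Eynard hold for twist knots, with a suitable characteristic, if $(o)+(\iota o)$ is replaced by $\pi^*D$?
\end{question}

The last step of our proof uses only that the curve is compact. For a curve of positive genus, however, the series $\Psi$ acquires monodromy, and this has to be corrected.

\begin{question}
What replaces Theorem~\ref{thm.1} for a knot whose character curve has positive genus?
\end{question}

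\appendix

\section{A table of curves}

In each row $t=w-1/R$, and the number of turning points is $2d-2$.
$$\renewcommand{\arraystretch}{1.35}
\begin{array}{r|c|c|l|l}
p&K_p&d&R&Q\\\hline
-1&4_1&2&1-w&1/(w-1)\\
2&5_2&3&w(w-1)&(w^2-w-1)/(w-1)\\
-2&6_1&4&-w(w^2-w-1)&(w-1)/(w^2-w-1)\\
3&7_2&5&(w^2-1)(w^2-w-1)&(w^3-w^2-2w+1)/(w^2-w-1)\\
-3&8_1&6&-(w^2-1)(w^3-w^2-2w+1)&(w^2-w-1)/(w^3-w^2-2w+1)
\end{array}$$

\end{document}
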